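\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[lemma]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sym}{\operatorname{Sym}}
\numberwithin{equation}{section}

\title{Perfect matchings and conservation laws in treeings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kun proved that a regular bipartite treeing can fail to have a measurable perfect matching, and Kun and T\'oth built treeings with a prescribed finite number of independent circulations. We prove the following for every $d\geq3$.
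\begin{enumerate}
\item The solution set of any measurable constraint satisfaction problem is the set of measurable perfect matchings of an ergodic, measurably bipartite, $d$-regular treeing.
\item The set of $d$-regular treeings with a measurable perfect matching is complete analytic. Hence no condition of Hall type characterizes them.
\item A local problem has a measurable solution on the generic $d$-regular treeing if and only if it has a balanced subproblem without conservation laws. This is a decidable condition.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

Measurable combinatorics asks which theorems on finite graphs survive when the graph lives on a probability space and the solution has to be measurable, see Kechris and Marks \cite{KM}. Its basic objects are the probability measure preserving (pmp) graphs, or \emph{graphings}. The acyclic ones are called \emph{treeings}.

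Hall's theorem is the central test case, because equidecompositions are perfect matchings. In a measurably bipartite graphing the measurable Hall condition gives matchings that miss a set of arbitrarily small measure, see \cite{BIS} for a recent general treatment. It does not give a perfect matching, as Laczkovich \cite{Lac} showed. Stronger hypotheses do: Lyons and Nazarov \cite{LN} used expansion, and Bernshteyn, Bowen and Weilacher \cite{BBW} recently treated unbalanced graphs without assuming invariance of the measure. Bowen, Kun and Sabok \cite{BKS} characterized the hyperfinite bipartite graphings with a measurable perfect matching by a reduction to the two-ended case. They remarked that a characterization for all graphings appeared to be out of reach.

Beyond the hyperfinite case, the known obstruction comes from \emph{circulations}, that is, divergence-free flows. Kun \cite{Kun} constructed regular bipartite treeings with no nonzero circulation, and hence with no measurable perfect matching. Kun and T\'oth \cite{KT} constructed treeings whose circulations form a space of any given finite dimension, and a $d$-regular treeing with exactly $d$ perfect matchings. Two general questions remain. Is there a criterion for the existence of a measurable perfect matching? And which problems, apart from matchings, does this kind of obstruction rule out? We answer both.

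A \emph{measurable constraint system} consists of a standard Borel space $\Omega$ of variables and a nonempty countable family of pairs $(R_j,\kappa_j)$, where $R_j\subseteq\{0,1\}^{k_j}$, $k_j\geq1$, and $\kappa_j$ is a probability measure on $\Omega^{k_j}$. A \emph{solution} is a Borel map $F:\Omega\to\{0,1\}$ such that, for every $j$,
\[\big(F(\omega_1),\dots,F(\omega_{k_j})\big)\in R_j\quad\text{for $\kappa_j$-a.e. }(\omega_1,\dots,\omega_{k_j}).\]
We identify solutions that agree almost everywhere for all one-dimensional marginals of all the $\kappa_j$. For example, the measurable $3$-colorings of a graphing on $X$ are the solutions of a system with $\Omega=X\times\{1,2,3\}$.

\begin{theorem}\label{thm:universal}
Let $d\geq3$. For every measurable constraint system there are an ergodic, measurably bipartite, $d$-regular treeing, a measurable set $E_0$ of its edges, and a measurable map $\omega:E_0\to\Omega$ such that the relation
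\[1_M|_{E_0}=F\circ\omega\]
is a bijection between the measurable perfect matchings $M$ of the treeing and the solutions $F$ of the system.
\end{theorem}

In finite graphs perfect matching is tractable and $3$-coloring is NP-complete. Theorem~\ref{thm:universal} says that in graphings the former simulates the latter, even in degree three and without cycles. A single constraint with $|R_1|=k$ gives a treeing with exactly $k$ measurable perfect matchings, for any $k\geq0$.

The $d$-regular graphings on a fixed atomless probability space form a Polish space $\G$ in the weak topology, and the treeings form a dense $G_\delta$ subset, see Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:complete}
For every $d\geq3$ the set of treeings in $\G$ with a measurable perfect matching is complete analytic. More precisely, it is analytic, and there is a Borel map $\tau\mapsto T_\tau$ from trees on $\N$ to ergodic, measurably bipartite, $d$-regular treeings such that $T_\tau$ has a measurable perfect matching if and only if $\tau$ has an infinite branch.
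\end{theorem}

All these treeings satisfy the measurable Hall condition. Any condition of the form ``every measurable set, function or potential satisfies a given Borel requirement'' defines a coanalytic set of graphings. Therefore no such condition is equivalent to the existence of a measurable perfect matching. This is the sense in which there is no measurable Hall theorem. For Borel solutions, results of a similar nature were proved by Todor\v{c}evi\'c and Vidny\'anszky \cite{TV} for colorings, and by Thornton \cite{Tho} for constraint satisfaction problems that are hard in the finite setting.

For the generic treeing, in the sense of Baire category in $\G$, we obtain a complete classification. A \emph{local problem} is given by a finite set $\Sigma$ with an involution $a\mapsto\bar a$, and a set $\cV\subseteq\Sigma^d$ invariant under permuting the coordinates. A \emph{solution} labels the directed edges so that reversing an edge replaces $a$ by $\bar a$, and the $d$ labels leaving any vertex form an element of $\cV$. The locally checkable labeling problems on regular trees studied in \cite{BCGGRV} take this form when a directed edge records the labels of both of its halves.

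A \emph{subproblem} is a nonempty permutation-invariant set $\cW\subseteq\cV$. We write $\Sigma_\cW$ for the set of labels occurring in it. The subproblem is \emph{balanced} if there is a permutation-invariant probability measure with support exactly $\cW$ whose one-dimensional marginal is invariant under $a\mapsto\bar a$. A \emph{conservation law} of a balanced subproblem is a nonconstant function $J:\Sigma_\cW\to\mathbb{C}$ such that, for some $\theta\in\mathbb{C}$,
\begin{equation}\label{eq:law}
J(a_2)+\dots+J(a_d)=\theta J(\bar a_1)\qquad\text{for all }(a_1,\dots,a_d)\in\cW .
\end{equation}
Thus $J$ turns every solution into an eigenfunction of the nonbacktracking operator. Circulations correspond to $\theta=1$.

\begin{theorem}\label{thm:class}
For $d\geq3$ and a local problem $\Pi$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\Pi$ has a balanced subproblem with no conservation law.
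\item[(ii)] $\Pi$ has a measurable solution on every $d$-regular treeing whose $L^2$ circulations form a finite dimensional space.
\item[(iii)] $\Pi$ has a measurable solution on the generic $d$-regular treeing.
\item[(iv)] $\Pi$ has a measurable solution on a nonmeager set of $d$-regular treeings.
\end{enumerate}
Moreover, condition (i) is decidable.
\end{theorem}

So the treeings of \cite{Kun,KT}, which were designed to have few solutions, solve every problem that is not excluded by a conservation law or by lack of balance. In the other direction, (i) is necessary for measurable solvability on all treeings, and so for Borel solvability on all regular forests. The closest earlier result is the characterization of the local problems with Baire measurable solutions on regular forests, due to Bernshteyn, see \cite{BCGGRV}. That class contains perfect matching.

Here are two examples. Let $K\subseteq\{1,\dots,d-1\}$ be nonempty, and ask for a spanning subgraph with all degrees in $K$. If $K=\{k\}$, then $J(a)=a-k/d$ is a conservation law on the labels $\{0,1\}$, with $\theta=-1$. If $|K|\geq2$, then comparing \eqref{eq:law} for two degrees gives $J(0)=J(1)$. So the problem is generically solvable exactly when $|K|\geq2$. A similar check shows that the generic treeing maps homomorphically to a finite graph exactly when that graph is not bipartite.

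As a by-product, we answer a question of Thornton recorded in \cite[Question 5.1]{KT}.

\begin{corollary}\label{cor:free}
For $k\geq2$ the generic pmp action of the free group $\mathbb{F}_k$ is essentially free, and its Schreier graphing has no measurable perfect matching.
\end{corollary}

\paragraph{Organization of the paper.} Section~\ref{sec:prelim} sets up spaces of labeled graphings. In Section~\ref{sec:generic} we determine the circulations of a generic labeled graphing. Section~\ref{sec:matchings} applies this to prove Theorems~\ref{thm:universal} and \ref{thm:complete} and Corollary~\ref{cor:free}. Theorem~\ref{thm:class} is proved in Section~\ref{sec:local}, and Section~\ref{sec:further} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d\geq3$ is fixed, $[d]=\{1,\dots,d\}$, and null sets are ignored.

\subsection{Graphings and circulations}

Let $(X,\lambda)$ be a standard probability space. The set of \emph{darts} is $E=X\times[d]$, with the product $\eta$ of $\lambda$ and the uniform measure. The dart $e=(x,i)$ starts at $o(e)=x$. A function on $X$ is also regarded as a function on $E$, via $o$.

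A \emph{$d$-regular graphing} on $X$ is an $\eta$-preserving involution $T$ of $E$. The darts $e$ and $Te$ form an edge joining $o(e)$ to $o(Te)$. Every $d$-regular graphing in the usual sense has this form, after a Borel enumeration of the neighbors of each vertex. We tolerate loops, multiple edges and fixed points of $T$. Put $\sigma(x,i)=(x,i+1 \bmod d)$. Then $\sigma$ and $T$ generate an action of $\Gamma=(\Z/d\Z)*(\Z/2\Z)$ on $E$, and $T$ is a treeing exactly when this action is essentially free.

For $s=\pm1$ let
\[Z_s(T)=\Big\{y\in L^2(E,\R): y\circ T=sy,\ \ \sum_{i=1}^d y(x,i)=0\text{ for a.e. }x\Big\}.\]
The elements of $Z_-(T)$ are the \emph{circulations}. A measurable perfect matching is a $T$-invariant set $M\subseteq E$ containing one dart at each vertex, so $1_M-1/d\in Z_+(T)$. For $h\in L^2(X)$ write $\nabla h=h\circ T-h$. We use the following form of the duality between circulations and potentials \cite{Lov}.

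\begin{lemma}\label{lem:dual}
\begin{enumerate}
\item[(a)] If $y\in Z_s(T)$, $u\in L^2(E)$ and $h\in L^2(X)$, then
$2\langle y,u\rangle=\langle y,(u-h)+s(u-h)\circ T\rangle$.
\item[(b)] If $c\in L^2(E)$ satisfies $c\circ T=-c$ and $c\perp Z_-(T)$, then $c$ is an $L^2$ limit of gradients $\nabla h$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), note that $y\perp h$ and $\langle y,s\,w\circ T\rangle=\langle y,w\rangle$ for every $w$. For (b), if $y\circ T=-y$ then $\langle y,\nabla h\rangle=-2\langle y,h\rangle$, and this vanishes for all $h$ exactly when $y\in Z_-(T)$.
\end{proof}

\subsection{Spaces of graphings}

We will use Rokhlin's theorem \cite{Rok} in the following form. Suppose that a measurable map from a standard finite measure space $Y$ to a standard Borel space $B$ has distribution $\nu$ and atomless conditional measures. Then $Y$ is isomorphic to $(B,\nu)\times[0,1]$ in such a way that the map becomes the projection.

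Let $\Sigma$ be a standard Borel space with a Borel involution $a\mapsto\bar a$. Given $\ell:E\to\Sigma$, write $\vec\ell(x)=(\ell(x,1),\dots,\ell(x,d))$. We call a measurable $\ell$ a \emph{labeling} if its distribution is invariant under $a\mapsto\bar a$ and the conditional measures of $\lambda$ given $\vec\ell$ are atomless. Set
\[\G(\ell)=\{T:\ T\text{ is a $d$-regular graphing on $X$ and }\ell\circ T=\bar\ell\}.\]
This set is nonempty: identify $E$ with $\Sigma\times[0,1]$ by Rokhlin's theorem and take $T(a,r)=(\bar a,r)$. It is closed in the group of measure preserving transformations of $E$ with the weak topology, so it is a Polish space. For constant $\ell$ we write $\G$. A property holds for the \emph{generic} $T$ if it holds on a comeager set.

For a finite partition $p:X\to[m]$ put $\hat p(x,i)=(p(x),i)$. The \emph{$p$-statistics} of $T$ is the distribution of $(\hat p(e),\hat p(Te))$. A basic neighborhood of $T$ consists of the graphings whose $p$-statistics are close to that of $T$, for some $p$. The next lemma lets us build approximations of $T$ on other spaces.

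\begin{lemma}\label{lem:transport}
Let $\ell$ be a labeling and $p$ a finite partition of $X$. Let $T'$ be a $d$-regular graphing on a space $X'$, with a finite partition $p'$ and a map $\ell':E'\to\Sigma$ satisfying $\ell'\circ T'=\overline{\ell'}$. Assume that $(\vec\ell\,',p')$ and $(\vec\ell,p)$ have the same distribution. Then some isomorphism $X'\times[0,1]\to X$ carries $\ell'$ to $\ell$, $p'$ to $p$, and $T'\times\mathrm{id}$ to an element of $\G(\ell)$.
\end{lemma}

\begin{proof}
Both $X'\times[0,1]$ and $X$ have atomless conditional measures over $\Sigma^d\times[m]$. Apply Rokhlin's theorem to each.
\end{proof}

\begin{lemma}\label{lem:treeings}
The treeings form a dense $G_\delta$ subset of $\G(\ell)$.
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma$, the measure of the fixed point set of $\gamma$ is the infimum of $\sum_{A\in\mathcal P}\eta(A\cap\gamma A)$ over finite partitions $\mathcal P$ of $E$. It is thus upper semicontinuous in $T$, and the treeings form a $G_\delta$ set.

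For density, let $\Gamma$ act diagonally on $E\times B$, where $B$ is a free pmp action. Identifying $\sigma^{i-1}((x,1),b)$ with the dart $((x,b),i)$ gives a treeing on $X\times B$ that projects onto $T$. Pull back $\ell$ and $p$, and apply Lemma~\ref{lem:transport}.
\end{proof}

\section{Circulations determined by labels}\label{sec:generic}

The results on matchings rest on the following theorem.

\begin{theorem}\label{thm:generic}
For every labeling $\ell$, the generic $T\in\G(\ell)$ is a treeing, and every element of $Z_+(T)\cup Z_-(T)$ is a measurable function of $\ell$.
\end{theorem}

\subsection{Strategy}

As in \cite{Kun,KT}, we destroy a candidate circulation by passing to a cover on which it has a potential, and then cutting the cover at a large height. The cut leaves loose darts, which have to be glued together. We treat only functions whose conditional expectation given the label is zero. For these, the loose darts at the top and at the bottom have the same distribution of labels. They can therefore be glued without adding vertices and without changing any label, however large the label space is. A category argument then replaces the inverse limit of \cite{Kun,KT}.

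\subsection{Construction}

For $u\in L^2(E)$, $s=\pm1$ and $\varepsilon>0$ let
\[O(u,s,\varepsilon)=\big\{T:\ \|(u-h)+s(u-h)\circ T\|_2<\varepsilon\text{ for some }h\in L^2(X)\big\}.\]
This set is open, because $T\mapsto w\circ T$ is continuous for each $w\in L^2(E)$.

\begin{proposition}\label{prop:dense}
Let $v:E\to\R$ be measurable with finitely many values, and let $u=v-\mathbb{E}[v\mid\ell]$. Then $O(u,s,\varepsilon)\cap\G(\ell)$ is dense in $\G(\ell)$.
\end{proposition}

\begin{proof}
Fix $T\in\G(\ell)$ and a finite partition $p$. Refining $p$, we may assume that $v$ is a function of $\hat p$. Then $u$ is a function of $(\ell,\hat p)$. Put
\[c=u+s\,u\circ T,\qquad C=2\|u\|_\infty .\]
We have $c\circ T=sc$ and $|c|\leq C$. Also $\mathbb{E}[c\mid\ell]=0$, since $T$ preserves the $\sigma$-algebra generated by $\ell$.

Let $K>C$ and $X'=X\times[-K,K]$, with normalized Lebesgue measure on the second factor. Its darts are the pairs $(e,t)$. Pull back $\ell$, $p$ and $u$, and let $h(x,t)=t$. Define
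\[T'(e,t)=\big(Te,\ s(c(e)-t)\big)\qquad\text{whenever }|c(e)-t|\leq K .\]
As $c\circ T=sc$, this is a measure preserving involution of its domain. The remaining darts form the two sets
\[L_{\rm top}=\{(e,t): t>K+c(e)\},\qquad L_{\rm bot}=\{(e,t):t<-K+c(e)\},\]
whose total measure is at most $C/(2K)$.

Write $c=c^+-c^-$. The label distributions of $L_{\rm top}$ and $L_{\rm bot}$ are the images under $\ell$ of the measures $c^-\eta/(2K)$ and $c^+\eta/(2K)$. They are equal, because $\mathbb{E}[c\mid\ell]=0$. Call their common value $\nu$. Then $2\nu$ is the image of the $T$-invariant measure $|c|\eta/(2K)$, so $\nu$ is invariant under $a\mapsto\bar a$.

The coordinate $t$ makes the conditional measures atomless. By Rokhlin's theorem we may identify each of $L_{\rm top}$ and $L_{\rm bot}$ with a copy of $(\Sigma,\nu)\times[0,1]$, respecting labels. Let $T'$ send $(a,r)$ to the point $(\bar a,r)$ of the same copy if $s=-1$, and of the other copy if $s=1$. Now $T'$ is a graphing on $X'$ with $\ell\circ T'=\bar\ell$.

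Consider $w=(u-h)+s(u-h)\circ T'$. Outside $L_{\rm top}\cup L_{\rm bot}$ we have $h+s\,h\circ T'=c$, so $w=0$. On $L_{\rm top}\cup L_{\rm bot}$ we have $|h+s\,h\circ T'|\leq C$, by the choice of the copy, so $|w|\leq2C$. Hence $\|w\|_2^2\leq2C^3/K$. Moreover, the $p$-statistics of $T'$ and $T$ differ by at most $C/(2K)$ in total variation. Take $K$ large and apply Lemma~\ref{lem:transport}. The isomorphism it provides respects $u$, since $u$ is a function of $(\ell,\hat p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Choose a countable family $\mathcal U$ of functions $u$ as in Proposition~\ref{prop:dense} that is dense in the orthogonal complement of the $\ell$-measurable functions. The generic $T$ is a treeing and lies in $O(u,s,1/n)$ for all $u\in\mathcal U$, $s=\pm1$ and $n\geq1$. By Lemma~\ref{lem:dual}(a), every $y\in Z_s(T)$ is then orthogonal to $\mathcal U$, and so it is $\ell$-measurable.
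\end{proof}

In particular, $Z_+(T)=Z_-(T)=\{0\}$ for the generic $T\in\G$.

\subsection{The elimination of eigenfunctions}

The next result is needed only for Theorem~\ref{thm:class}. The adjacency operator of $T$ is the self-adjoint operator on $L^2(X)$ given by $A_Tg(x)=\sum_i g(o(T(x,i)))$.

\begin{proposition}\label{prop:eigen}
Let $\xi\in\R$. For the generic $T\in\G$, every $g\in L^2(X)$ with $A_Tg=\xi g$ is constant.
\end{proposition}

\begin{proof}
Let $u:X\to\R$ have mean zero and finitely many values, and let $\varepsilon>0$. The set of those $T$ for which $\|u-(A_T-\xi)h\|_2<\varepsilon$ for some $h$ is open. It suffices to show that it is dense. Indeed, generically $\ker(A_T-\xi)$ is then orthogonal to a countable dense family of such $u$.

Fix $T$ and a finite partition $p$, with classes of positive measure, such that $u$ is a function of $p$. Let $\mu$ be the distribution of $\hat p$ on $[m]\times[d]$. Let $Q$ be the transition matrix from $\hat p(e)$ to $\hat p(Te)$, which is reversible with respect to $\mu$. For $0<\rho<1$ let $Q_\rho$ be the transition matrix that follows $Q$ with probability $\rho$, and otherwise jumps to an independent sample of $\mu$.

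Consider the tree-indexed Markov chain on $\Gamma$ with values in $[m]\times[d]$ and marginal $\mu$, in which a $\sigma$-step adds one to the second coordinate, and a step by the generator of order two follows $Q_\rho$. Its law is $\Gamma$-invariant. Its product with a free action is the dart space of a treeing $T_\rho$, whose vertices are the $\sigma$-orbits. This treeing carries a partition distributed as $p$, whose statistics tends to that of $T$ as $\rho\to1$. By Lemma~\ref{lem:transport}, it is enough to prove that $u\perp\ker(A_{T_\rho}-\xi)$ for all but finitely many $\rho$.

Write $A=A_{T_\rho}$, and let $N_n$ be the operator that sums over the sphere of radius $n$. Put $Rw(k,i)=\sum_{j\neq i}w(k,j)$. For $n\geq1$,
\[\langle u,N_nu\rangle=d\,\langle u,Q_\rho(RQ_\rho)^{n-1}u\rangle_\mu=\rho^n d\,\langle u,Q(RQ)^{n-1}u\rangle_\mu ,\]
because $Q$ and $R$ preserve the functions of mean zero, and $Q_\rho=\rho Q$ on these. Hence $\sum_{n\geq0}\langle u,N_nu\rangle z^n=G(\rho z)$ for a rational function $G$ that does not depend on $\rho$.

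The relations $AN_1=N_2+d$ and $AN_n=N_{n+1}+(d-1)N_{n-1}$ for $n\geq2$ give
\[\sum_{n\geq0} N_nz^n=(1-z^2)\big(1-zA+(d-1)z^2\big)^{-1}.\]
With $\zeta(z)=z^{-1}+(d-1)z$, we obtain for small $z\neq0$
\begin{equation}\label{eq:resolvent}
\big\langle(\zeta(z)-A)^{-1}u,u\big\rangle=\frac{z\,G(\rho z)}{1-z^2}.
\end{equation}
The function $\zeta$ maps the half-disc $\{\operatorname{Im}z>0,\ |z|<(d-1)^{-1/2}\}$ conformally onto the lower half-plane, so \eqref{eq:resolvent} holds on this half-disc. As $\delta\downarrow0$, the preimage of $\xi-i\delta$ tends to a point $z_0$ with $0<|z_0|<1$.

For all but finitely many $\rho$, the point $\rho z_0$ is not a pole of $G$. Then $\langle(\xi-i\delta-A)^{-1}u,u\rangle$ stays bounded as $\delta\downarrow0$. Its imaginary part is at least $\|Pu\|_2^2/\delta$, where $P$ is the projection onto $\ker(A-\xi)$. Thus $Pu=0$.
\end{proof}

\section{Perfect matchings}\label{sec:matchings}

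\subsection{Simulating constraint systems}

We first reduce an arbitrary constraint to constraints of the type ``exactly one out of three''. This is a form of Schaefer's reduction \cite{Sch}, with some extra properties that we need. The symbol $\zero$ denotes a distinguished variable, set to $0$ in the lemma.

\begin{lemma}\label{lem:gadget}
For every $R\subseteq\{0,1\}^k$ there is a finite system of equations, each saying that a sum of three variables (not necessarily distinct) equals $1$, in the variables $\zero,x_1,\dots,x_k$ and some auxiliary variables, such that
\begin{enumerate}
\item[(a)] an input $x\in\{0,1\}^k$ extends to a $\{0,1\}$-valued solution if and only if $x\in R$, and the extension is unique;
\item[(b)] the input $x=(0,\dots,0)$ extends to a $\{-1,0,1\}$-valued solution;
\item[(c)] every $x_i$ occurs, and every equation shares a variable with an equation containing $\zero$.
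\end{enumerate}
\end{lemma}

\begin{proof}
The equation $x+x'+\zero=1$ forces $x'=1-x$. Given $x,y$ and their negations $x',y'$, the equations
\[x+z_{00}+z_{01}=1,\quad x'+z_{10}+z_{11}=1,\quad y+z_{00}+z_{10}=1,\quad y'+z_{01}+z_{11}=1\]
have a unique Boolean solution, in which $z_{ij}$ is the indicator of $(x,y)=(i,j)$. So we can implement negation and conjunction. Negate every input, and implement a circuit whose last gate is a negation and whose output $q$ is the indicator of $x\notin R$. Finally add the equation $q+q+b=1$ with a new variable $b$. In Boolean variables it forces $q=0$ and $b=1$. It can always be satisfied with $b=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Apply Lemma~\ref{lem:gadget} to each $R_j$, and let $A_j$ be the set of auxiliary variables. Pad every equation with $d-3$ copies of $\zero$. Set
\[\Omega'=\Omega\sqcup\{\zero,\one\}\sqcup\bigsqcup_j\big(\Omega^{k_j}\times A_j\big).\]
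An equation belonging to $R_j$ and a tuple $\vec\omega\in\Omega^{k_j}$ determine a $d$-tuple in $\Omega'$: substitute $\omega_i$ for $x_i$, and $(\vec\omega,a)$ for each $a\in A_j$.

Let $X_0$ be the disjoint union of one copy of $(\Omega^{k_j},\kappa_j)$ for each $j$ and each equation belonging to $R_j$, together with one further point. Give these countably many parts positive weights adding up to $1$. Each $x\in X_0$ carries a tuple $(a_1(x),\dots,a_d(x))$ in $\Omega'$, where the further point carries $(\one,\zero,\dots,\zero)$.

Call a Borel map $F':\Omega'\to\{0,1\}$ a \emph{transversal} if $\sum_iF'(a_i(x))=1$ for a.e. $x\in X_0$. We identify transversals that agree on almost all of these tuples. The further point forces $F'(\zero)=0$ and $F'(\one)=1$. By (a) and (c) of Lemma~\ref{lem:gadget}, restriction to $\Omega$ is a bijection from the transversals to the solutions of the system.

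Now let $X=X_0\times\{\pm1\}\times[0,1]$ with the product measure, and let $\Sigma=\Omega'\times\{\pm1\}$ with $\overline{(a,\epsilon)}=(a,-\epsilon)$. Then
\[\ell\big((x,\epsilon,r),i\big)=(a_i(x),\epsilon)\]
is a labeling. Denote its first coordinate by $\ell_0:E\to\Omega'$. By Theorem~\ref{thm:generic} there is a treeing $T\in\G(\ell)$ such that all elements of $Z_+(T)$ are functions of $\ell$. As they are $T$-invariant, they are functions of $\ell_0$. The sign $\epsilon$ is a measurable bipartition of $T$.

If $F'$ is a transversal, then $F'\circ\ell_0$ is the indicator of a perfect matching. Conversely, if $M$ is a measurable perfect matching, then $1_M-1/d\in Z_+(T)$. So $1_M=F'\circ\ell_0$ for some $F'$, which has to be a transversal. Take $E_0=\ell_0^{-1}(\Omega)$ and $\omega=\ell_0|_{E_0}$.

It remains to prove ergodicity. By Lemma~\ref{lem:gadget}(b) there is a Borel map $F_0:\Omega'\to\{-1,0,1\}$ that vanishes on $\Omega$ and has sum $1$ on every tuple. Then $y_0=F_0\circ\ell_0-1/d$ belongs to $Z_+(T)$ and vanishes nowhere. If $I$ is a measurable union of components, then $1_Iy_0\in Z_+(T)$. Hence $1_I=\phi\circ\ell_0$ for some $\phi$. The function $\phi$ is constant on almost every tuple, so by Lemma~\ref{lem:gadget}(c) it equals $\phi(\zero)$ almost everywhere.
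\end{proof}

\subsection{Complexity}

We use two facts from descriptive set theory. The set of trees on $\N$ with an infinite branch is complete analytic \cite[27.1]{Kec}. A Borel subset of a product of two Polish spaces, all of whose sections are nonmeager, contains the graph of a Borel function \cite[Section 18.B]{Kec}.

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
The pairs $(T,M)$ with $M$ a perfect matching of $T$ form a closed subset of the product of $\G$ and the measure algebra of $E$. So the set in question is analytic.

For hardness we encode countable disjunctions by an irrational rotation, whose use as an obstruction goes back to \cite{Lac}. Let $\alpha$ be irrational, and partition $\R/\Z$ into intervals $I_n$, $n\in\N$, of positive length. Consider the system with variables $x_w$ and $x_{w,t}$, for $w\in\N^{<\N}$ and $t\in\R/\Z$. Its constraints are $x_\emptyset=1$ and, for every $w$ and $n$ and a uniform random $t\in I_n$,
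\[\big(x_w=1\text{ and }x_{wn}=0\big)\ \Longrightarrow\ x_{w,t}\neq x_{w,t+\alpha}.\]

If $x_w=1$ and $x_{wn}=0$ for all $n$, then the constraints for $w$ have no measurable solution, because rotation by $2\alpha$ is ergodic. If $x_{wn}=1$ for some $n$, then they are solved by letting $x_{w,t}$ be the parity of the least $k\geq0$ with $t+k\alpha\in I_n$. If $x_w=0$, they are void. So a set $P\subseteq\N^{<\N}$ has the form $\{w:x_w=1\}$ for a solution exactly when $\emptyset\in P$ and every element of $P$ has a child in $P$. A tree $\tau$ contains such a set exactly when it has an infinite branch.

Construct $X_0$ for this system as in the previous proof. For each $w$ add a new variable $x'_w$ to $\Omega'$, and add to $X_0$ two points of equal positive weight carrying
\[(x_w,x'_w,\zero,\dots,\zero)\qquad\text{and}\qquad(\zero,\one,\zero,\dots,\zero).\]
They impose no condition on the old variables. Define $X$ and $\ell$ as before. Let $\varphi_w$ be the measure preserving involution of $E$ that exchanges the second darts of the vertices above these two points, keeping the coordinates $\epsilon$ and $r$. For the labeling $\ell\circ\varphi_w$ the two tuples become
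\[(x_w,\one,\zero,\dots,\zero)\qquad\text{and}\qquad(\zero,x'_w,\zero,\dots,\zero),\]
which force $x_w=0$ and $x'_w=1$.

For a tree $\tau$ let $\varphi_\tau=\prod_{w\notin\tau}\varphi_w$ and $\ell_\tau=\ell\circ\varphi_\tau$. The $\varphi_w$ have disjoint supports, so $\varphi_\tau$ is a well-defined involution that depends continuously on $\tau$. The tuples of $\ell_\tau$ admit a transversal exactly when $\tau$ has an infinite branch. Also, $T\mapsto\varphi_\tau T\varphi_\tau$ is a homeomorphism from $\G(\ell)$ onto $\G(\ell_\tau)$.

Let $\mathcal U$ be the countable family from the proof of Theorem~\ref{thm:generic} for $\ell$. Then $\{u\circ\varphi_\tau:u\in\mathcal U\}$ is such a family for $\ell_\tau$. Let $B$ be the set of pairs $(\tau,T)$ with $T\in\G(\ell)$ such that $\varphi_\tau T\varphi_\tau$ is a treeing lying in $O(u\circ\varphi_\tau,+1,1/n)$ for all $u\in\mathcal U$ and $n\geq1$. The set $B$ is $G_\delta$. All its sections $B_\tau$ are comeager, by Lemma~\ref{lem:treeings} and Proposition~\ref{prop:dense}. Choose a Borel map $\tau\mapsto S_\tau\in B_\tau$, and put $T_\tau=\varphi_\tau S_\tau\varphi_\tau$.

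All elements of $Z_+(T_\tau)$ are functions of $\ell_\tau$. As in the previous proof, $T_\tau$ is measurably bipartite and its perfect matchings correspond to the transversals. The proof of ergodicity applies as well, with $F_0(x'_w)=1$.
\end{proof}

\subsection{Free groups}

\begin{proof}[Proof of Corollary~\ref{cor:free}]
Let $d=2k$, and let $\Sigma$ consist of the generators of $\mathbb{F}_k$ and their inverses, with $\bar a=a^{-1}$. Let $\ell(x,i)$ be the $i$-th element of $\Sigma$. Then $\G(\ell)$ is the space of pmp actions of $\mathbb{F}_k$ on $X$, and the treeings are the free actions. By Theorem~\ref{thm:generic}, a measurable perfect matching of the generic action has the form $\ell^{-1}(S)$ with $S=S^{-1}$. Such a set contains an even number of darts at each vertex, a contradiction.
\end{proof}

\section{Local problems}\label{sec:local}

\subsection{Strategy}

The necessity of condition (i) in Theorem~\ref{thm:class} will follow from Section~\ref{sec:generic}. For sufficiency we alternate two steps. Without conservation laws, an almost solution can be \emph{repaired} to a nearby exact fractional solution. On a treeing with few circulations, a fractional solution can be \emph{rounded} to a nearby almost solution with arbitrarily small error. The almost solutions obtained in this way converge.

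Fix a balanced subproblem $\cW$, witnessed by a measure $\pi$ with marginal $\pi_1$. For a measurable $f:X\to\cW$, write $f(x,i)$ for the $i$-th entry of $f(x)$. A dart $e$ is \emph{bad} if $f(Te)\neq\overline{f(e)}$. The \emph{defect} $\operatorname{def}(f)$ is the measure of the set of vertices with a bad dart.

If $q$ assigns a signed measure $q_x$ on $\cW$ to each vertex $x$, we write $q_{(x,i)}$ for the $i$-th marginal of $q_x$. A \emph{fractional solution} is a measurable assignment of probability measures with $q_{Te}=\overline{q_e}$ for all $e$. The constant assignment $\pi$ is an example. The distance of $f$ from $q$ is
\[\Delta(f,q)=\int_X\big(1-q_x(f(x))\big)\,d\lambda(x).\]

\subsection{Repair}

Let $V$ and $W$ be the spaces of real signed measures of total mass zero on $\Sigma_\cW$ and on $\cW$, respectively. For $\mu\in W$ let $\mu_i\in V$ be its $i$-th marginal. Define subspaces of $V$ by $U_0=\{0\}$ and
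\[U_{n+1}=\{\mu_1:\ \mu\in W\text{ and }\overline{\mu_2},\dots,\overline{\mu_d}\in U_n\}.\]
By induction the sequence is increasing, so it is constant from $r=|\Sigma_\cW|$ on. Put $U=U_r$.

\begin{lemma}\label{lem:algebra}
The subproblem $\cW$ has no conservation law if and only if $U=V$.
\end{lemma}

\begin{proof}
Let $J$ be a conservation law. If $\theta=0$, then any $d-1$ entries of a tuple in $\cW$ have $J$-sum zero, which forces $J=0$. So $\theta\neq0$. Integrating \eqref{eq:law} gives $\theta J(\overline{\mu_1})=\sum_{i\geq2}J(\mu_i)$ for $\mu\in W$. By induction, $J(\bar m)=0$ for all $m\in U_n$. As $J$ is nonconstant, $U\neq V$.

Conversely, suppose $U\neq V$. If $\overline{\mu_2},\dots,\overline{\mu_d}\in U$, then $\mu_1\in U$. So $(\overline{\mu_2},\dots,\overline{\mu_d})\mapsto\mu_1$ induces a well-defined linear map from a subspace of $(V/U)^{d-1}$ to $V/U$. The subspace and the map are invariant under permuting the $d-1$ coordinates. Extend the map linearly to $(V/U)^{d-1}$ and average over the permutations. This yields an endomorphism $L$ of $V/U$ with
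\[\mu_1\equiv L(\overline{\mu_2}+\dots+\overline{\mu_d})\pmod U\qquad\text{for all }\mu\in W .\]

Choose a nonzero complex-valued linear functional $J'$ on $V/U$ with $J'\circ L=\kappa J'$ for some $\kappa\in\mathbb{C}$. It is given by a nonconstant function on $\Sigma_\cW$, which we normalize to have $\pi_1$-mean zero. Apply $J'$ with $\mu=\delta_{(a_1,\dots,a_d)}-\pi$. Since $\overline{\pi_1}=\pi_1$, we get
\[J'(a_1)=\kappa\big(J'(\bar a_2)+\dots+J'(\bar a_d)\big)\qquad\text{for all }(a_1,\dots,a_d)\in\cW.\]
Here $\kappa\neq0$, because $J'\neq0$. So $J(a)=J'(\bar a)$ is a conservation law with $\theta=1/\kappa$.
\end{proof}

\begin{lemma}[Repair lemma]\label{lem:repair}
If $\cW$ has no conservation law, then there is a constant $C\geq1$ with the following property. For every $d$-regular treeing, every measurable $f:X\to\cW$ and every integer $n\geq C$, there is a fractional solution $q$ with
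\[\Delta(f,q)\leq C/n+d^n\operatorname{def}(f).\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:algebra}, $V=U_r$. For each $j<r$ fix a linear map that assigns to $m\in U_{j+1}$ a witness $\mu\in W$ as in the definition of $U_{j+1}$. Given a dart $e$ and $m\in V$, place the witness for $m$ at $o(e)$, with its coordinates permuted so that its marginal at $e$ is $m$. Continue in the same way at the other neighbors of $o(e)$, moving away from the edge $\{e,Te\}$. The process stops after $r$ levels.

We call the resulting assignment $\mu$ the \emph{correction} for $(e,m)$. It is supported on vertices at distance less than $r$ from $o(e)$, and satisfies
\[\mu_e=m,\qquad\mu_{Te}=0,\qquad\mu_{Te'}=\overline{\mu_{e'}}\quad\text{for }e'\notin\{e,Te\}.\]
By linearity, $\|\mu_x\|_1\leq C_0\|m\|_1$ for all $x$, with a constant $C_0\geq1$ depending only on $\cW$.

Let $\pi_{\min}$ be the smallest mass of an element of $\cW$, and set $C=2C_0d^{r+1}/\pi_{\min}$. Let $D$ be the set of vertices with a bad dart, and put
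\[g(x)=\min\{1-C/n,\ \operatorname{dist}(x,D)/n\},\qquad q^0_x=\pi+g(x)(\delta_{f(x)}-\pi).\]
Then $q^0_x\geq(C/n)\pi$. Consider the mismatch $m(e)=\overline{q^0_{Te}}-q^0_e\in V$. If $e$ is bad, then $g$ vanishes at both ends of $e$, so $m(e)=0$. Otherwise $m(e)=\nabla g(e)\,(\delta_{f(e)}-\pi_1)$. In both cases $\|m(e)\|_1\leq2/n$.

Choose measurably one dart $e$ from each edge, and obtain $q$ by adding to $q^0$ the corrections for all the pairs $(e,m(e))$. Then $q_{Te}=\overline{q_e}$ everywhere. A vertex is affected by at most $d^{r+1}$ corrections, so $\|q_x-q^0_x\|_1\leq(C/n)\pi_{\min}$. Hence each $q_x$ is a probability measure, and $q_x(f(x))\geq g(x)$. Finally, $g=1-C/n$ outside a set of measure at most $d^n\lambda(D)$.
\end{proof}

\subsection{Rounding}

In this subsection $T$ is a $d$-regular treeing with $\dim Z_-(T)<\infty$. We first show that every set of edges is almost a cut.

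\begin{lemma}\label{lem:cut}
For every measurable $T$-invariant $S\subseteq E$ and every $\varepsilon>0$ there is a measurable $b:X\to\{0,1\}$ such that $\eta\big(S\,\triangle\,\{e:b(e)\neq b(Te)\}\big)<\varepsilon$.
\end{lemma}

\begin{proof}
Write $S=S_0\sqcup TS_0$. The measure $\eta$ is atomless and $Z_-(T)$ is finite dimensional. By Lyapunov's convexity theorem there is a partition $S_0=S_1\sqcup S_2$ with $\int_{S_1}y\,d\eta=\int_{S_2}y\,d\eta$ for all $y\in Z_-(T)$. Let $c$ be $1$ on $S_1\cup TS_2$, $-1$ on $S_2\cup TS_1$, and $0$ elsewhere. Then $c\circ T=-c$ and $c\perp Z_-(T)$.

By Lemma~\ref{lem:dual}(b) there is an $h$ with $\|\nabla h-c\|_1<\varepsilon$. For a uniform random $t\in[0,1]$, the probability that $\nabla\lfloor h+t\rfloor(e)\neq c(e)$ is at most $|\nabla h(e)-c(e)|$. So $b=\lfloor h+t\rfloor\bmod2$ works for some $t$.
\end{proof}

The conclusion of the next lemma also appears in the work of Goldbring, Seward and Tucker-Drob \cite{GST} on existentially closed actions, see also Berenstein, Henson and Ibarluc\'ia \cite{BHI}. Here we derive it from the scarcity of circulations.

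\begin{lemma}\label{lem:cocycle}
Let $\alpha:E\to\Sym(N)$ be measurable with $\alpha(Te)=\alpha(e)^{-1}$, and let $\varepsilon>0$. There is a measurable $\beta:X\to\Sym(N)$ such that $\alpha(e)\beta(e)=\beta(Te)$ outside a set of darts of measure less than $\varepsilon$.
\end{lemma}

\begin{proof}
Let $|\gamma|$ be the least number of transpositions with product $\gamma$. This length is invariant under conjugation and inversion. Put $\alpha^\beta(e)=\beta(Te)^{-1}\alpha(e)\beta(e)$. It suffices to show that $m=\inf_\beta\int|\alpha^\beta|\,d\eta$ is zero.

Suppose $m>0$. Let $0<\delta<m/(3N^3)$, and take $\alpha'=\alpha^\beta$ with $\int|\alpha'|\,d\eta<m+\delta$. Then $\alpha'\neq1$ on a set of measure at least $m/N$. So for some transposition $t$ the set
\[S=\{e:|t\alpha'(e)|<|\alpha'(e)|\}\]
has measure at least $m/N^3$. Since $|t\gamma|=|\gamma t|=|t\gamma^{-1}|$ for all $\gamma$, the set $S$ is $T$-invariant.

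Take $b$ from Lemma~\ref{lem:cut}, with error less than $\delta$, and replace $\beta$ by $\beta t^b$. This replaces $\alpha'(e)$ by $t^{b(Te)}\alpha'(e)t^{b(e)}$. The length is unchanged if $b(e)=b(Te)$. Otherwise it drops by one if $e\in S$, and grows by at most one if $e\notin S$. The new integral is therefore at most $m+3\delta-m/N^3<m$, a contradiction.
\end{proof}

\begin{lemma}[Rounding lemma]\label{lem:round}
For every fractional solution $q$, every measurable $f:X\to\cW$ and every $\varepsilon>0$, there is a measurable $f':X\to\cW$ with
\[\operatorname{def}(f')<\varepsilon\qquad\text{and}\qquad\lambda(f'\neq f)\leq3\Delta(f,q)+\varepsilon.\]
\end{lemma}

\begin{proof}
Let $N$ be large. Choose measurably a list $a^1(x),\dots,a^N(x)$ of elements of $\cW$ in which the multiplicity of each $a\in\cW$ differs from $Nq_x(a)$ by at most one. Write $a^k(x,i)$ for the $i$-th entry of $a^k(x)$.

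Since $q_{Te}=\overline{q_e}$, the multiplicity vectors of the lists $(\overline{a^k(e)})_k$ and $(a^k(Te))_k$ are at $\ell^1$-distance at most $2|\cW|$. So there is a permutation $\alpha(e)\in\Sym(N)$ such that
\[a^{\alpha(e)k}(Te)=\overline{a^k(e)}\]
for all but at most $|\cW|$ values of $k$. Choose $\alpha$ measurably, with $\alpha(Te)=\alpha(e)^{-1}$. Take $\beta$ from Lemma~\ref{lem:cocycle}, with error less than $1/N$, and put $f_k(x)=a^{\beta(x)k}(x)$.

A dart with $\alpha(e)\beta(e)=\beta(Te)$ is bad for at most $|\cW|$ of the maps $f_k$. Hence the average of $\operatorname{def}(f_k)$ over $k$ is at most $d(|\cW|+1)/N$. The average of $\lambda(f_k\neq f)$ is at most $\Delta(f,q)+1/N$. By Markov's inequality, for some $k$ both quantities are at most three times these bounds. Take $f'=f_k$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
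\emph{(i)$\Rightarrow$(ii).} Let $\cW$ be a balanced subproblem with no conservation law, and let $T$ be a treeing with $\dim Z_-(T)<\infty$. Take $C$ from Lemma~\ref{lem:repair}, and choose integers $n_j\geq2^jC$. We construct maps $f_j:X\to\cW$ with $\operatorname{def}(f_j)\leq2^{-j}d^{-n_j}$.

Lemma~\ref{lem:round}, applied to the constant fractional solution $\pi$, gives $f_1$. Given $f_j$, Lemma~\ref{lem:repair} gives a fractional solution $q$ with $\Delta(f_j,q)\leq2\cdot2^{-j}$. Then Lemma~\ref{lem:round} gives $f_{j+1}$ with the required defect and with $\lambda(f_{j+1}\neq f_j)\leq7\cdot2^{-j}$. By the Borel--Cantelli lemma the sequence $f_j$ stabilizes almost everywhere. Its limit has defect zero.

\emph{(ii)$\Rightarrow$(iii)$\Rightarrow$(iv).} These follow from Theorem~\ref{thm:generic} and the Baire category theorem.

\emph{(iv)$\Rightarrow$(i).} By Theorem~\ref{thm:generic} and Proposition~\ref{prop:eigen}, there is a treeing $T$ with a measurable solution $f$ such that $Z_\pm(T)=\{0\}$, and all eigenfunctions of $A_T$ with algebraic eigenvalue are constant. Symmetrize the distribution of $(f(x,1),\dots,f(x,d))$ over the permutations of the coordinates. The resulting measure shows that its support $\cW$ is a balanced subproblem.

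Suppose that $J$ is a conservation law of $\cW$. Choosing for each $a\in\Sigma_\cW$ one tuple with first entry $\bar a$, we see from \eqref{eq:law} that $\theta$ is an eigenvalue of an integer matrix. In particular, $\theta$ is algebraic. The function $y=J\circ f$ is nonconstant, as every label of $\Sigma_\cW$ is used with positive probability.

We reach a contradiction by the computation underlying the Ihara--Bass formula \cite{Bass}. Put $g(x)=\sum_iy(x,i)$. Then \eqref{eq:law} says
\begin{equation}\label{eq:nb}
g-y=\theta\,y\circ T .
\end{equation}
Composing with $T$ and eliminating $y\circ T$ gives
\begin{equation}\label{eq:nb2}
(1-\theta^2)y=g-\theta\,g\circ T .
\end{equation}
Summing over the darts at a vertex yields $\theta A_Tg=(d-1+\theta^2)g$. So either $g=0$, or $g$ is an eigenfunction with algebraic eigenvalue. In both cases $g$ is constant.

If $\theta^2\neq1$, then \eqref{eq:nb2} shows that $y$ is constant. If $\theta=\pm1$, then integrating \eqref{eq:nb} gives $(d-1-\theta)g=0$, so $g=0$. Now \eqref{eq:nb} shows that the real and imaginary parts of $y$ belong to $Z_{-\theta}(T)=\{0\}$. Both cases contradict the fact that $y$ is nonconstant.

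\emph{Decidability.} There are finitely many subproblems. Being balanced is the feasibility of a rational system of linear equations and strict inequalities. By Lemma~\ref{lem:algebra}, the absence of conservation laws is equivalent to $U_r=V$, which is checked by linear algebra over $\mathbb{Q}$.
\end{proof}

\section{Further directions}\label{sec:further}

\paragraph{One-ended graphings.} The gluing in Proposition~\ref{prop:dense} relies on having no cycles to preserve. In the hyperfinite case, regular one-ended bipartite graphings have measurable perfect matchings \cite{BKS}. Our results do not settle what happens in general.

\begin{question}
Does every regular one-ended bipartite graphing have a measurable perfect matching?
\end{question}

\paragraph{All treeings.} Theorem~\ref{thm:class} does not classify the problems that are solvable on every treeing. For example, a homomorphism to a long odd cycle exists generically. It does not exist on the Bernoulli graphing of the regular tree, whose spectral gap keeps the measure of independent sets away from $1/2$.

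\begin{question}
Is it decidable whether a local problem has a measurable solution on every $d$-regular treeing?
\end{question}

\paragraph{Problems that distinguish the generators.} Lemma~\ref{lem:algebra} uses the symmetry of the constraint under all permutations of the neighbors, which reduces the analysis to a single matrix $L$. For a subshift of finite type over $\mathbb{F}_k$ one obtains several matrices, and they need not have a common eigenvector.

\begin{question}
Which subshifts of finite type over $\mathbb{F}_k$ admit an equivariant measurable map from the generic pmp action?
\end{question}

\end{document}
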